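\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{nul}{}[section]
\newtheorem{dfn}[nul]{Definition}
\newtheorem{rmk}[nul]{Remark}
\newtheorem{cnstr}[nul]{Construction}
\newtheorem{cnv}[nul]{Convention}
\newtheorem{rec}[nul]{Recollection}
\newtheorem{qst}[nul]{Question}
\newtheorem{prb}[nul]{Problem}
\theoremstyle{plain}
\newtheorem{thm}[nul]{Theorem}
\newtheorem{prop}[nul]{Proposition}
\newtheorem{lem}[nul]{Lemma}
\newtheorem{cor}[nul]{Corollary}

\newcommand{\Ss}{\mathbb{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\bP}{\mathrm{bP}}
\newcommand{\MO}[1]{\mathrm{MO}\langle #1\rangle}
\newcommand{\BO}[1]{\mathrm{BO}\langle #1\rangle}
\newcommand{\tv}{\tilde v}
\DeclareMathOperator{\Ext}{Ext}
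\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}

\title{The geography problem in the metastable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Burklund and Senger determined which homotopy $(2n-1)$-spheres bound $(n-1)$-connected manifolds. For large $n$, Burklund, Hahn and Senger went on to treat spheres of dimension up to $\frac{12}{5}n-o(n)$.

We prove that a homotopy sphere of dimension at most $3n-O(\log n)$ which bounds an $(n-1)$-connected manifold also bounds a parallelizable manifold. We also show that this fails in dimension $3n+15$ for infinitely many $n$. This proves a conjecture of Burklund--Hahn--Senger and shows that the constant $3$ in it is optimal. The main step is to prove that the $2$-primary Adams spectral sequence is $v_1$-periodic above slope $1/6$, up to a logarithmic error. The counterexamples are products of Mahowald's classes $\eta_j$ with the image of $J$.
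\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Call a compact, smooth, oriented manifold \emph{almost closed} if its boundary is a homotopy sphere. Any attempt to list highly connected manifolds by their handle decompositions runs into the following problem.

\begin{prb}\label{prb:main}
Decide which almost closed, $(n-1)$-connected manifolds can be completed to closed smooth manifolds by attaching a disk.
\end{prb}

In dimension $2n$ this is the high-dimensional geography problem, which goes back to Wall \cite{Wall}. Building on \cite{Stolz,Boundaries} and much other work, Burklund and Senger solved it for $n\neq 63$ \cite{BS}. The Kervaire invariant problem on which the case $n=63$ depends has since been settled by Lin, Wang and Xu \cite{LWX}.

Recall the exact sequence $0\to\bP_{m+1}\to\Theta_m\to\coker(J)_m$ of Kervaire and Milnor \cite{KM}. Here $\Theta_m$ is the group of homotopy $m$-spheres, $m\geq5$, and $\bP_{m+1}$ is the cyclic subgroup of those which bound parallelizable manifolds. The heart of \cite{BS} is the theorem that, for $n>2$ and $n\neq 9,12$, a homotopy $(2n-1)$-sphere which bounds an $(n-1)$-connected manifold lies in $\bP_{2n}$. This invites a question.

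\begin{qst}\label{qst:main}
How large can $m$ be, relative to $n$, before a homotopy $m$-sphere outside $\bP_{m+1}$ bounds an $(n-1)$-connected manifold?
\end{qst}

\begin{thm}\label{thm:main}
There is a constant $C$ for which the following hold.
\begin{enumerate}
\item If $n\geq 2$ and $5\leq m\leq 3n-42\log_2 n-C$, then every homotopy $m$-sphere which bounds an $(n-1)$-connected manifold also bounds a parallelizable manifold.
\item If $n=2^i-8$ with $i\geq4$, then some homotopy $(3n+15)$-sphere bounds an $(n-1)$-connected manifold and does not bound a parallelizable manifold.
\end{enumerate}
\end{thm}

In the range of (1), the only obstruction in Problem \ref{prb:main} is therefore the classical one.

\begin{thm}\label{thm:geography}
Let $W$ be an almost closed, $(n-1)$-connected manifold of dimension $d$, where $6\leq d\leq 3n-42\log_2n-C$. If $d$ is odd, then $W$ can be closed up by a disk. If $d$ is even, then $W$ can be closed up after boundary connected sum with some number of copies of the Milnor or Kervaire plumbing, and this number is unique modulo $|\bP_d|$.
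\end{thm}

\begin{rmk}\label{rmk:new}
The conclusion of Theorem \ref{thm:main}(1) was previously known in the following cases beyond the stable range.
\begin{itemize}
\item For $m=2n-1$, with the exceptions above, by \cite{BS}.
\item For $m=2n$ and $n\neq4,8,9$, by Senger and Zhang \cite{SZ}.
\item For $2n-1\leq m\leq 2n+2$ and $n>232$, by Burklund, Hahn and Senger \cite{Boundaries}.
\item For $m\leq\frac{12}{5}n-o(n)$, by the same authors \cite[Theorem 1.7]{Inertia}. Away from the prime $2$ they reach $m\leq 3n-4$, and we use that result here.
\end{itemize}
Examples as in Theorem \ref{thm:main}(2) were known for some small $n$; see \cite{BS,SZ,Abdallah}.
\end{rmk}

Let $\MO n$ be the Thom spectrum over $\BO n=\tau_{\geq n}\mathrm{BO}$. Following \cite{Inertia}, write $\alpha(n)$ for the least $m$ such that the kernel of the unit map $\pi_m\Ss\to\pi_m\MO n$ is not contained in the image of $J$. Conjecture 1.10 of \cite{Inertia} predicts that $\alpha(n)\geq 3n-o(n)$. Question 2.5 of that paper asks whether $\alpha(n)/n$ tends to $3$ along a subsequence, and notes that no estimate of the upper limit was known. Our results are deduced from the following theorem, which proves the conjecture and answers the question about subsequences.

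\begin{thm}\label{thm:alpha}
There is a constant $C$ such that, for all $n\geq2$,
\[3n-42\log_2n-C<\alpha(n)\leq 5n+34.\]
If $n=2^i-8$ with $i\geq4$, then $\alpha(n)\leq 3n+15$. In particular, $\liminf_n\alpha(n)/n=3$.
\end{thm}

Stolz observed that the lower bound would follow from a vanishing line of slope $1/6$ for the $v_1$-torsion classes in the mod $2$ Adams spectral sequence \cite[pp.~XX--XXI]{Stolz}. The existence of such a line is \cite[Conjecture 1.9]{Inertia}. Davis and Mahowald obtained slope $3/10$ \cite{DM89}, and Burklund obtained slope $1/4$ with a sublinear error \cite[Appendix B]{Boundaries}. At odd primes the optimal slope is due to Burklund; see the discussion in \cite[\S1]{Inertia}. To state our result, let $\ord$ be the $2$-adic valuation and put
\[\lambda(k)=\max_{l\geq0}\,\bigl(\ord(k+l)-l\bigr),\qquad\text{so that}\quad 0\leq\lambda(k)\leq\log_2k.\]

\begin{thm}\label{thm:line}
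There is a constant $C_0$ with the following property. If $k\geq1$ and $x\in\pi_k\Ss_{(2)}$ has Adams filtration at least
\[\frac k6+6\lambda(k)+C_0\]
and maps to zero in $\pi_kL_{K(1)}\Ss$, then $x=0$.
\end{thm}

Let us explain where the improvement in slope comes from. As in \cite{DM89,Gonzalez,Boundaries}, we lift $x$ through a second Adams tower, here that of $\BP$, and pay for each step with some Adams filtration. These payments add up to a linear loss. We show that the loss comes only from the $v_1$-local part of the tower, where it averages at most $19$ per step. On the $v_1$-torsion part, the nilpotence theorem lets each step \emph{gain} any prescribed amount, at the price of an additive constant. A finite localization of synthetic spectra separates the two parts, so that the gain can be chosen to cancel the loss.

\begin{rmk}
Our results leave three things open. First, the constants $C$ and $C_0$ come from the nilpotence theorem and are not explicit, so Theorem \ref{thm:main}(1) says nothing new in any specified low dimension. Second, we do not know whether the logarithmic terms are necessary. In particular we prove \cite[Conjecture 1.9]{Inertia} only up to the term $6\lambda(k)$, which is bounded outside a set of stems of arbitrarily small density. Third, we show that $\limsup_n\alpha(n)/n$ lies between $3$ and $5$, but we do not determine it.
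\end{rmk}

\subsection{An outline of the paper}
Section \ref{sec:geometry} derives the geometric theorems from homotopy theory. Section \ref{sec:examples} constructs the counterexamples. In Section \ref{sec:reduction} we reduce the lower bound on $\alpha(n)$ to Theorem \ref{thm:line}. Section \ref{sec:algebra} contains two algebraic estimates, and Section \ref{sec:line} uses them to prove Theorem \ref{thm:line}. Section \ref{sec:app} gives applications to inertia groups and to Adams filtration bounds.

\section{Closing up highly connected manifolds}\label{sec:geometry}

The passage between manifolds and the unit map is standard; compare \cite[Satz 1.7]{Stolz}.

\begin{lem}\label{lem:dictionary}
Let $n\geq2$ and $m\geq5$.
\begin{enumerate}
\item If $m<\alpha(n)$, then a homotopy $m$-sphere which bounds an $(n-1)$-connected manifold lies in $\bP_{m+1}$.
\item Suppose that $m\equiv3\bmod4$, that $m\geq2n-1$, and that some $x\in\pi_m\Ss$ outside the image of $J$ dies in $\MO n$. Then some homotopy $m$-sphere outside $\bP_{m+1}$ bounds an $(n-1)$-connected manifold.
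\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $\Sigma=\partial W$ with $W$ $(n-1)$-connected. If $m<n-1$, then $W$ is contractible. Otherwise choose a stable framing of $\Sigma$. The normal bundle of $W$ lifts to $\BO n$. The fiber of $\BO n\to\mathrm{BO}$ has no homotopy above degree $n-2$, so this lift agrees on $\Sigma$ with the one given by the framing. Thus the framed bordism class of $\Sigma$ dies in $\MO n$. It therefore lies in the image of $J$, and $\Sigma\in\bP_{m+1}$.

For (2), represent $x$ by a framed homotopy sphere, as is possible in odd dimensions \cite{KM}. This sphere is not in $\bP_{m+1}$. It bounds a $\BO n$-manifold, which surgery below the middle dimension makes $(n-1)$-connected.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:geography}, given Theorem \ref{thm:alpha} and Corollary \ref{cor:upper}]
Apply Lemma \ref{lem:dictionary}(1) to the lower bound on $\alpha(n)$, and Lemma \ref{lem:dictionary}(2) to the class in degree $3n+15\equiv7\bmod 8$ supplied by Corollary \ref{cor:upper}. This proves Theorem \ref{thm:main}. In Theorem \ref{thm:geography} we then have $\partial W\in\bP_d$. This group vanishes for $d$ odd, and is generated by the boundary of the plumbing for $d$ even \cite{KM}.
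\end{proof}

\section{Counterexamples from the $\eta_j$ family}\label{sec:examples}

\begin{cnv}
In this section and in Sections \ref{sec:algebra} and \ref{sec:line}, everything is localized at $2$. We write $\Omega^\bullet(N)$ for the normalized cobar complex of a $\BP_*\BP$-comodule $N$, and $\Ext^{s,t}(N)$ for its cohomology. We omit $N$ when $N=\BP_*$. We set $v_0=2$, $I=(v_0,v_1,\dots)$ and $P=\BP_*\BP/I=\F_2[t_1,t_2,\dots]$.
\end{cnv}

Mahowald constructed classes $\eta_j\in\pi_{2^j}\Ss$ detected by $h_1h_j$ for all $j\geq3$ \cite{Mah77}. Let $\rho_{8k-1}$ generate the image of $J$ in degree $8k-1$. The goal of this section is the following theorem.

\begin{thm}\label{thm:product}
If $8\leq 8k\leq2^{j-1}-8$, then $\rho_{8k-1}\eta_j$ is not in the image of $J$.
\end{thm}

\begin{cor}\label{cor:upper}
We have $\alpha(n)\leq5n+34$ for all $n\geq2$. If $n=2^i-8$ with $i\geq4$, then a class in $\pi_{3n+15}\Ss$ outside the image of $J$ dies in $\MO n$.
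\end{cor}

\begin{proof}
The image of $J$ dies in $\MO n$ in degrees $m\geq n-1$: a bundle on $S^{m+1}$ lifts to $\BO n$, and its Thom spectrum is the cofiber of the corresponding class. The kernel of the unit map is an ideal, so $\rho_{8k-1}\eta_j$ dies in $\MO n$ whenever $n\leq8k$.

For the second claim take $8k=n$ and $j=i+1$. For the first, take $k=\lceil n/8\rceil$ and the least $j$ with $2^{j-1}\geq8k+8$. Then $2^j\leq32k$, so $2^j+8k-1\leq 40k-1\leq5n+34$.
\end{proof}

The reason for the theorem is that $\eta_j$ supports a $v_1$-tower of length about $2^{j-2}$ on the Adams--Novikov $2$-line. This is visible in Shimomura's computation of that line; see \cite[\S5.4]{Green}. We prove what we need about the tower directly, and use an Adams operation to compare multiplication by $\rho_{8k-1}$ with multiplication by $v_1^{4k}$.

\subsection{Adams operations on the cobar complex}

\begin{rec}\label{rec:BP}
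We use the following facts from \cite[\S\S4.3, 5.2--5.4]{Green}.
\begin{enumerate}
\item $\eta_R(v_n)\equiv\sum_{i=0}^nv_it_{n-i}^{2^i}\bmod I^2$, and $\Ext^0(\BP_*/2)=\F_2[v_1]$.
\item For $u$ odd, $\Ext^{1,2u}\cong\Z/2$ is generated by $\frac12d(v_1^u)$, which is $v_1^{u-1}t_1$ modulo $2$.
\item $\Ext^{1,8k}$ is cyclic of order $2^{\ord(k)+4}$, and the image of $J$ in degree $8k-1$ maps isomorphically onto it.
\item $P$ is the dual Steenrod algebra with degrees doubled, with $\Delta t_n=\sum t_i\otimes t_{n-i}^{2^i}$. The map from the Adams--Novikov $\mathrm E_2$-page to the Adams $\mathrm E_2$-page factors through the cohomology of $P$.
\end{enumerate}
\end{rec}

The next lemma is a cochain-level form of an observation of Burklund \cite[Proposition 2.5]{Big}. Let $M^0=\BP_*\otimes\Q$ and $M^1=v_1^{-1}\BP_*/2^\infty$.

\begin{lem}\label{lem:adams}
Let $\ell\in\Z_{(2)}^\times$, and let $\phi$ multiply internal degree $2u$ by $\ell^u$. There are maps $H\colon\Omega^s\to\Omega^{s-1}$ preserving internal degree, such that
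\[dH+Hd=\phi-1\qquad\text{and}\qquad H(xy)=H(x)\phi(y)+(-1)^{s}xH(y)\quad\text{for }x\in\Omega^s.\]
Moreover, $\ell^u-1$ annihilates $\Ext^{*,2u}(N)$ if $N$ is $\BP_*$ or a quotient comodule of $M^0$ or $M^1$.
\end{lem}

\begin{proof}
An $s$-cochain is a function on strings of $s$ composable strict isomorphisms of $2$-typical formal group laws. The map $\phi$ is induced by the functor $F\mapsto\ell^{-1}F(\ell x,\ell y)$. The series $\epsilon=\ell^{-1}[\ell]_F(x)$ is a natural strict isomorphism from the identity to this functor. The associated prism operator
\[(Hf)(g_1,\dots,g_{s-1})=\sum_{i=0}^{s-1}(-1)^if(g_1,\dots,g_i,\epsilon,\phi g_{i+1},\dots,\phi g_{s-1})\]
satisfies both identities.

The same construction applies over $M^0$ and over $v_1^{-1}\BP_*/2^i$, and hence to $M^1$. Since $H$ is linear over the leftmost copy of $\BP_*$, it preserves the cobar complex of every subcomodule. It therefore descends to quotients.
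\end{proof}

Taking $\ell=-1$, we see that $\Ext^{*,2u}$ is killed by $2$ when $u$ is odd.

\subsection{The products}

Fix $j\geq5$, and put $q=2^{j-1}$ and $u=q+1$. The class $\eta_j$ has Adams filtration $2$ and lies in a positive even stem, so its Adams--Novikov filtration is exactly $2$. Let $y\in\Omega^{2,2u}$ be a cocycle detecting it. Its reduction $\bar y$ modulo $I$ is nonzero in the cohomology of $P$. That cohomology is spanned in this bidegree by $t_1\otimes t_1^q$. Since $u$ is odd, we can choose $z\in\Omega^{1,2u}$ with $dz=2y$.

\begin{lem}\label{lem:leading}
We have $z\equiv\sum_{n\geq0}v_np_n\bmod I^2$ for some $p_n\in P$, and the coefficient of $t_1^q$ in $p_1$ is $1$.
\end{lem}

\begin{proof}
Modulo $I$, the cochain $z$ is a primitive of $P$ whose degree is not a power of $2$, so it vanishes. This gives the expansion. Comparing coefficients of $v_0$ in $dz=2y$ modulo $I^2$ gives
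\[\bar y=dp_0+\sum_{n\geq1}t_n\otimes p_n.\]
Let $\sigma_i\colon P\to\F_2$ be the coefficient of $t_1^i$ in the monomial basis, and put
\[\Lambda=\sigma_q\otimes\sigma_1+\sigma_{q-1}\otimes\sigma_2+\sigma_1\otimes\sigma_q.\]
We claim that $\Lambda$ vanishes on coboundaries. Set $t_2,t_3,\dots$ to zero in both factors, and write $a=t_1\otimes1$ and $b=1\otimes t_1$. The coproduct then sends $t_1$ to $a+b$, $t_2$ to $ab^2$, and the other generators to zero. Only the monomials $t_1^{q+1}$ and $t_1^{q-2}t_2$ can contribute. Their contributions are $2(q+1)+\binom{q+1}2$ and $0+1+1$, which are both even.

It follows that $1=\Lambda(t_1\otimes t_1^q)=\Lambda(\bar y)=\sigma_q(p_1)$.
\end{proof}

\begin{lem}\label{lem:tower}
If $4k+1<q/2$, then there is no $f\in\BP_*$ with $v_1^{4k}z\equiv df\bmod(2,I^{4k+2})$.
\end{lem}

\begin{proof}
Suppose that there is, and work modulo $2$. Since $v_1$ is invariant, we may assume that no power of $v_1$ occurs as a monomial of $f$. By Lemma \ref{lem:leading}, $v_1^{4k}z$ has $I$-adic order exactly $4k+1$ and contains the monomial $v_1^{4k+1}t_1^q$. In particular $f\neq0$.

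Let $f_b$ be the part of $f$ of lowest polynomial degree $b$. Take the part of $df$ of order $b$, and set $v_2,v_3,\dots$ to zero. By Recollection \ref{rec:BP}(1), the result is
\[f_b(v_1,\,v_1t_1^2,\,v_1t_2^2,\,\dots),\]
which is nonzero. Hence $b=4k+1$, and this polynomial contains $v_1^{4k+1}t_1^q$. That term can only come from a monomial of $f_b$ divisible by $v_2^{q/2}$, which is impossible because $q/2>b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Let $r\in\Omega^{1,8k}$ be a cocycle detecting $\rho_{8k-1}$. It suffices to prove that $ry$ is not a coboundary. Indeed, no differential can hit the Adams--Novikov $3$-line, so the product then has filtration exactly $3$. Nonzero elements of the image of $J$ in its stem have filtration $1$.

Put $e=\ord(k)+4$, and write $2^er=dg$. The element $g$ is invariant and nonzero modulo $2$, so $g\equiv v_1^{4k}\bmod2$. Let $H$ be the homotopy of Lemma \ref{lem:adams} for $\ell=5$. Since $\ord(5^{4k}-1)=e$, we have
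\[H(r)=2^{-e}(5^{4k}-1)g\equiv v_1^{4k}\mod2.\]
Next, $H(y)-\frac12(5^u-1)z$ is a cocycle, and $\frac12(5^u-1)$ is even. By Recollection \ref{rec:BP}(2), $H(y)$ is cohomologous modulo $2$ to $\varepsilon v_1^{u-1}t_1$ for some $\varepsilon\in\{0,1\}$.

Now suppose that $ry$ is a coboundary. Since $\phi\equiv1\bmod2$, the cochain $H(ry)$ is a coboundary modulo $2$. The product formula for $H$ shows that
\begin{equation}\label{eq:relation}
v_1^{4k}y+\varepsilon r\,v_1^{u-1}t_1\quad\text{is a coboundary modulo }2.
\end{equation}
Put $\xi=gz+\varepsilon rv_1^u$. Then $\frac12d\xi$ is an integral cocycle which reduces modulo $2$ to the cochain in \eqref{eq:relation}. Its class in $\Ext^{2,2u+8k}$ is therefore divisible by $2$. This group is killed by $2$, so the class is zero.

Thus $\xi$ is congruent modulo $2$ to an integral cocycle of degree $2(u+4k)$. Applying Recollection \ref{rec:BP}(2) again, we find $f\in\BP_*$ with
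\[v_1^{4k}z\equiv df\mod(2,v_1^u).\]
Since $4k+1<q/2<u$, this contradicts Lemma \ref{lem:tower}.
\end{proof}

\section{Reduction to a vanishing line}\label{sec:reduction}

The argument in this section is that of Stolz \cite{Stolz}. We include it in order to keep track of the error term.

\begin{prop}\label{prop:filtration}
Let $m\geq1$. Every element of the kernel of $\pi_m\Ss_{(2)}\to\pi_m\MO n_{(2)}$ has Adams filtration at least $\frac n2-\log_2(m+1)-2$.
\end{prop}

\begin{proof}
Let $r\equiv0,1,2,4\bmod8$. Stong's computation \cite{Stong} shows that the Postnikov map $\BO r\to K(\pi_r\mathrm{BO},r)$ is surjective on mod $2$ cohomology in degrees less than $2^{r/2}$. Hence $\BO{r+1}\to\BO r$ is zero on reduced homology in those degrees. By the Thom isomorphism, so is $\MO{r+1}/\Ss\to\MO r/\Ss$.

An element of the kernel factors as
\[\Ss^{m+1}\to\MO n/\Ss\to\MO{n-1}/\Ss\to\cdots\to\MO1/\Ss\to\Ss^1.\]
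Choose minimal $2$-local cell structures and restrict to $(m+1)$-skeleta. Each $r\equiv0,1,2,4\bmod8$ with $2\log_2(m+1)<r\leq n-1$ then contributes a map which is zero on homology. There are at least $\frac n2-\log_2(m+1)-2$ such $r$.
\end{proof}

\begin{rec}\label{rec:J}
For $m\geq3$, the $2$-local image of $J$ maps isomorphically onto the kernel of $\pi_mL_{K(1)}\Ss\to\pi_mL_{K(1)}\mathrm{KO}$. Together with Adams's $\mu$-family, it generates $\pi_mL_{K(1)}\Ss$. For $m\geq1$ we have $\pi_mL_1\Ss\cong\pi_mL_{K(1)}\Ss$. See \cite{Adams,Quillen,Bousfield}.
\end{rec}

At odd primes we quote the following result.

\begin{thm}[{\cite[Theorem 3.2]{Inertia}}]\label{thm:odd}
If $p$ is odd, $n\geq176$ and $2n+2\leq m\leq3n-4$, then the kernel of $\pi_m\Ss_{(p)}\to\pi_m\MO n_{(p)}$ is the $p$-local image of $J$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:alpha}, given Theorem \ref{thm:line}]
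The upper bounds are Corollary \ref{cor:upper}. The unit map is injective in degrees below $n-1$, so let
\[n-1\leq m\leq3n-42\log_2n-C.\]
By taking $C$ large, we may assume that $n$ is as large as we like.

At odd primes, apply Theorem \ref{thm:odd}. If $m<2n+2$, first replace $n$ by $\lfloor m/2\rfloor-1$, which can only enlarge the kernel.

Now let $x$ be in the $2$-local kernel. The orientation $\MO n\to\mathrm{MSpin}\to\mathrm{ko}$ shows that $x$ dies in $\mathrm{KO}$. By Recollection \ref{rec:J}, we can subtract an element of the image of $J$ so that $x$ becomes $K(1)$-locally trivial. The new $x$ is still in the kernel, because $m\geq n-1$. Since $m+1\leq3n$,
\[\Bigl(\frac n2-\log_2(m+1)-2\Bigr)-\Bigl(\frac m6+6\lambda(m)+C_0\Bigr)\geq\frac{3n-m}6-7\log_2(3n)-2-C_0,\]
and the right side is positive for $C$ large. Proposition \ref{prop:filtration} and Theorem \ref{thm:line} now give $x=0$.
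\end{proof}

\section{Two algebraic estimates}\label{sec:algebra}

\subsection{The $v_1$-local estimate}

Let $M=v_1^{-1}\BP_*/2$. Let $F^bM$ be the subcomodule spanned by the monomials $v_1^{e_1}v_2^{e_2}\cdots$ with $\sum e_i\geq b$. The calculation below follows the one Miller made at odd primes \cite{Miller}.

\begin{lem}\label{lem:local-alg}
If $b<\frac t2-j$, then the map $\Ext^{j,t}(M/F^bM)\to\Ext^{j,t}(M/F^{b-1}M)$ is zero.
\end{lem}

\begin{proof}
We compute the $\mathrm E_2$-page of the filtered complex $\Omega^\bullet(M)$. Setting $v_2,v_3,\dots$ to zero under both units gives the Hopf algebra
\[\Sigma(1)=\F_2[v_1^{\pm1}][t_1,t_2,\dots]/(t_i^2-v_1^{2^i-1}t_i)\]
of \cite[\S6.1]{Green}. Filter it by the power of $v_1$ in front of a squarefree monomial in the $t_i$. Its associated graded is $\F_2[v_1^{\pm1}]\otimes E$, where $E=P/(t_1^2,t_2^2,\dots)$ is a primitively generated exterior algebra. The map from $\Omega^\bullet(M)$ to the cobar complex of $\Sigma(1)$ preserves filtrations.

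By Recollection \ref{rec:BP}(1), the assignment $v_n\mapsto v_1t_{n-1}^2$ for $n\geq2$ identifies the $P$-comodule $\gr M$ with
\[\F_2[v_1^{\pm1}][t_1^2,t_2^2,\dots]=\F_2[v_1^{\pm1}]\mathbin{\square}_EP.\]
By change of rings, the two spectral sequences agree from $\mathrm E_1$ onwards, and
\[\mathrm E_1=\F_2[v_1^{\pm1}][x_1,x_2,\dots],\qquad x_i=[t_i].\]

The coproduct is determined by $\sum^F\Delta t_n=\sum^Ft_i\otimes t_l^{2^i}$, and $F(x,y)\equiv x+y+v_1xy$ modulo $v_1^2$. Modulo filtration $2$, this shows that $t_1$ and $t_2$ are primitive and that
\[\Delta t_n\equiv t_n\otimes1+1\otimes t_n+v_1t_{n-1}\otimes t_{n-1}\qquad(n\geq3).\]
For $n=2$, the last term cancels against $t_1\otimes t_1^2$. For $n\geq3$, the terms $t_i\otimes t_{n-i}^{2^i}$ with $0<i<n$ have filtration at least $3$. Thus $d_1x_1=d_1x_2=0$ and $d_1x_n=v_1x_{n-1}^2$ for $n\geq3$. Since $x_2^2,x_3^2,\dots$ is a regular sequence,
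\[\mathrm E_2=\F_2[v_1^{\pm1},x_1,x_2]/(x_2^2).\]
In cohomological degree $j$ and internal degree $t$, this is concentrated in filtrations $\frac t2-j$ and $\frac t2-j-2$.

Now let $z\in\Omega^{j,t}(M)$ satisfy $dz\in F^b$. Suppose that $z\in F^{b'}$ with $b'\leq b-2$. Then $z$ defines a class in $\mathrm E_2$ of filtration $b'<\frac t2-j-2$, and this class vanishes. So $z$ can be moved into $F^{b'+1}$ by adding a coboundary. After finitely many steps, $z$ lies in $F^{b-1}$.
\end{proof}

\subsection{The torsion estimate}

We use the following consequence of Jeff Smith's construction of finite complexes. For the construction see \cite[\S8.3 and Appendix C]{Orange}, and for this formulation see the proof of \cite[Theorem 3.30]{Mathew}.

\begin{thm}[Smith]\label{thm:smith}
For every $K>0$, there are a nonzero finite $2$-local spectrum $Z$ with torsion-free homology and a constant $c_Z$ such that $\Ext^{j,t}(\BP_*Z)=0$ for $t<Kj-c_Z$.
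\end{thm}

\begin{lem}\label{lem:smith}
With $K$ and $Z$ as above, let $N$ be a $2$-power torsion comodule concentrated in degrees at least $t_0$. Then $\Ext^{j,t}(N\otimes_{\BP_*}\BP_*Z)=0$ for $t<t_0+Kj-c_Z$.
\end{lem}

\begin{proof}
The module $\BP_*Z$ is free. Coning off $v_0,v_1,\dots$ in turn, the long exact sequences show that the vanishing range of Theorem \ref{thm:smith} holds for each $\BP_*Z/(v_0,\dots,v_n)$. It therefore holds for their colimit $\BP_*Z/I$.

By filtered colimits and extensions, we may assume that $2N=0$. The $I$-adic filtration on $N$ is then finite in each degree, so we may assume that $IN=0$. Finally, filter $N$ by degree. The quotients are sums of copies of $\Sigma^d\BP_*/I$ with $d\geq t_0$.
\end{proof}

\section{The vanishing line}\label{sec:line}

In this section we prove Theorem \ref{thm:line}. We work in Pstr\k{a}gowski's category of $\F_2$-synthetic spectra, with unit $\one$.

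\begin{rec}\label{rec:syn}
We grade by stem and Adams filtration, so that $\nu\Ss^k=\Ss^{k,0}$, $\Sigma=\Sigma^{1,-1}$ and $\tau\in\pi_{0,-1}\one$. We use the following facts from \cite{Pst} and \cite[\S9]{Boundaries}.
\begin{enumerate}
\item The functor $\nu$ is symmetric monoidal and preserves sums. It preserves cofiber sequences which are short exact on mod $2$ homology. The objects $\nu X$ with $X$ finite are compact and dualizable, and their shifts generate.
\item Inverting $\tau$ is a symmetric monoidal, colimit-preserving functor to spectra, and $\tau^{-1}\nu X\simeq X$.
\item A class in $\pi_k\Ss$ of Adams filtration at least $a$ lifts to $\pi_{k,a}\one$. In particular $2=\tau\tv_0$ for some $\tv_0\in\pi_{0,1}\one$.
\item Put $B=\nu\BP$. The Adams spectral sequence of $\BP$ collapses, so $\pi_{*,a}B=I^a$, where $I^a=\BP_*$ for $a\leq0$. That is,
\[R:=\pi_{*,*}B=\Z_{(2)}[\tau,\tv_0,\tv_1,\dots]/(\tau\tv_0-2),\qquad|\tv_n|=(2^{n+1}-2,1).\]
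\end{enumerate}
Since $\BP$ is an $\mathbb E_4$-ring \cite{BM}, we may form quotients, localizations and tensor products of $B$-modules.
\end{rec}

\subsection{Segments of the Adams--Novikov tower}

Let $T$ be the fiber of $\one\to B$, so that $T=\Sigma^{-1}\nu(\BP/\Ss)$. Put $T_s=T^{\otimes s}$ for $s\geq0$ and $T_s=\one$ for $s<0$. For $s\leq s'$, let $T_{s,s'}$ be the cofiber of $T_{s'}\to T_s$. We write $\theta\colon T_{s,s'}\to T_{s-1,s'-1}$ for the natural map.

For a synthetic spectrum $W$, put $N_aW=\pi_{*,a}(B\otimes W)$. The $B$-module $B\otimes B$ is free on the monomials in the $t_i$, which have filtration $0$. Hence each $N_aW$ is a $\BP_*\BP$-comodule, and the spectral sequence of the tower $T_\bullet\otimes W$ has
\begin{equation}\label{eq:E2}
\mathrm E_1^j(W)_{k,a}=\pi_{k,a}(T_{j,j+1}\otimes W),\qquad\mathrm E_2^j(W)_{k,a}=\Ext^{j,k+j}(N_{a-j}W).
\end{equation}
Both groups vanish for $j<0$. We will only use finite segments of the tower, so convergence plays no role.

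\begin{lem}\label{lem:segment}
Let $s<s'$, and let $a_s\geq a_{s+1}\geq\dots\geq a_{s'-1}$ be integers. Suppose that $\tau^{a_j-a_{j+1}}$ kills $\mathrm E_2^j(W)_{k,a_j}$ for $s\leq j\leq s'-2$. Then $\tau^{a_s-a_{s'-1}}\theta$ kills $\pi_{k,a_s}(T_{s,s'}\otimes W)$.
\end{lem}

\begin{proof}
Let $y_s$ be an element of this group. We construct $y_j\in\pi_{k,a_j}(T_{j,s'}\otimes W)$ having the same image in $T_{s-1,s'}\otimes W$ as $\tau^{a_s-a_j}y_s$.

Given $y_j$ with $j\leq s'-2$, its image in $\mathrm E_1^j$ is a $d_1$-cycle. After multiplication by $\tau^{a_j-a_{j+1}}$, this image equals $d_1z$ for some $z\in\mathrm E_1^{j-1}$. Let $\partial\colon\Sigma^{-1}T_{j-1,j}\to T_{j,s'}$ be the boundary map. Then $\tau^{a_j-a_{j+1}}y_j-\partial z$ lifts to a class $y_{j+1}$. It has the required image because $\partial z$ dies in $T_{j-1,s'}\otimes W$.

Finally, $y_{s'-1}$ dies in $T_{s-1,s'-1}\otimes W$.
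\end{proof}

\subsection{Separating the torsion part from the local part}

Davis and Mahowald constructed a self-map $\Sigma^2Y\to Y$ of $Y=\Ss/2\otimes\Ss/\eta$ which is a $K(1)$-equivalence and is zero on mod $2$ homology \cite{DM81}. Its cofiber $A_1$ has type $2$.

\begin{cnstr}
Let $U\to\one\to L$ be the finite localization away from $\nu A_1$ \cite[\S3.3]{HPStr}. Thus $U$ lies in the localizing ideal generated by $\nu A_1$, and $\nu A_1\otimes L=0$. Inverting $\tau$ gives $\tau^{-1}L=L_1^f\Ss$. This is $L_1\Ss$, by the telescope conjecture at height one \cite{Mah81,Bousfield}.

Let $G$ be the fiber of $\one\to\tau^{-1}L$, and put
\[X^0=(\tv_0^{-1}L)/\tau^\infty,\qquad X^1=(L/\tv_0^\infty)/\tau^\infty.\]
There are fiber sequences $U\to G\to\Sigma^{-1}L/\tau^\infty$ and $L/\tau^\infty\to X^0\to X^1$. They give an object $G'$ and fiber sequences
\begin{equation}\label{eq:G}
G'\to G\to\Sigma^{-1}X^0,\qquad U\to G'\to\Sigma^{-2}X^1.
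\end{equation}
\end{cnstr}

\begin{lem}\label{lem:homology}
We have $B\otimes U\simeq\Sigma^{-2}B/(\tv_0^\infty,\tv_1^\infty)$. Moreover:
\begin{enumerate}
\item $N_aU$ is $2$-power torsion and is concentrated in degrees at least $6a-4$.
\item For $i=0,1$, the comodule $N_aX^i$ is a quotient of $M^i$.
\item Multiplication by $\tv_0$ is a surjection $N_{a-1}X^1\to N_aX^1$ with kernel $M/F^aM$. On these kernels, $\tau$ acts by the projections.
\end{enumerate}
\end{lem}

\begin{proof}
The module $\BP_*Y$ is free over $\BP_*/2$ on generators in degrees $0$ and $2$. Since the self-map is zero on homology, its matrix is $v_1$ times a triangular matrix. Since it is a $K(1)$-equivalence, that triangular matrix is invertible. So $\BP_*A_1$ is free over $\BP_*/(2,v_1)$ on two generators. As it is concentrated in even degrees, the $\BP$-module $\BP\otimes A_1$ is a sum of two shifts of $\BP/(2,v_1)$. The maps $2$ and $v_1$ are zero on homology, so Recollection \ref{rec:syn}(1) shows that $B\otimes\nu A_1$ is a sum of two shifts of $B/(\tv_0,\tv_1)$.

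Let $U'=\Sigma^{-2}B/(\tv_0^\infty,\tv_1^\infty)$, and let $L'$ be the cofiber of $U'\to B$. The object $U'$ is built by colimits from shifts of $B/(\tv_0,\tv_1)$, so $U'\otimes L=0$. Also $L'/(\tv_0,\tv_1)=0$, so $L'\otimes\nu A_1=0$ and hence $L'\otimes U=0$. It follows that $B\otimes U\simeq U'$ and $B\otimes L\simeq L'$.

The module $R/(\tv_0^\infty,\tv_1^\infty)$ is spanned by the products of $\tv_0^{-1}\tv_1^{-1}$ with monomials in $\tau,\tv_0^{-1},\tv_1^{-1},\tv_2,\tv_3,\dots$. Each such product has bidegree $(t,a)$ with $t-6a\geq10$. Desuspending twice lowers $t-6a$ by $14$, which gives (1).

From $B\otimes L\simeq L'$, we see that the $B$-homologies of $\tv_0^{-1}L$, $L/\tv_0^\infty$ and $L/\tv_0$ are
\[\tv_0^{-1}R,\qquad\tv_1^{-1}R/\tv_0^\infty\qquad\text{and}\qquad\tv_1^{-1}R/\tv_0.\]
These are $\tau$-torsion free, and inverting $\tau$ gives the comodules $M^0$, $M^1$ and $M$. This proves (2). The last of the three is $F^aM$ in filtration $a$, which gives (3).
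\end{proof}

\subsection{The loss on the local part}

For $t>0$, put $e(t)=\ord(t)+1$.

\begin{prop}\label{prop:local}
Let $k\geq1$, $j\geq0$ and $a\leq k/2$. Then $\tau^{e(k+j+1)}$ kills $\mathrm E_2^j(\Sigma^{-1}X^0)_{k,a}$, and $\tau^{2e(k+j+2)}$ kills $\mathrm E_2^j(\Sigma^{-2}X^1)_{k,a}$.
\end{prop}

\begin{proof}
By \eqref{eq:E2}, the two groups are $\Ext^{j,t}(N_bX^i)$ for $i=0,1$, where $t=k+j+i+1$ and $b=a-j-i-1$. They vanish if $t$ is odd. If $t$ is even, then $\ord(3^{t/2}-1)\leq e(t)$. Write $e=e(t)$. Lemmas \ref{lem:adams} and \ref{lem:homology}(2) show that the groups are killed by $2^e=\tv_0^e\tau^e$. This settles the case $i=0$, since $\tv_0$ is invertible on $X^0$.

Now let $i=1$ and $y\in\Ext^{j,t}(N_bX^1)$. The class $\tau^ey$ is killed by $\tv_0^e$, so it comes from $\Ext^{j,t}$ of the kernel of the surjection $\tv_0^e\colon N_{b-e}X^1\to N_bX^1$. By Lemma \ref{lem:homology}(3), this kernel has a filtration of length $e$, compatible with $\tau$, whose quotients are $M/F^{b'}M$ with $b'\leq b$. We have $b<\frac t2-j$. By Lemma \ref{lem:local-alg}, $\tau$ kills $\Ext^{j,t}(M/F^{b'}M)$ for every $b'\leq b$. Hence $\tau^e$ kills $\Ext^{j,t}$ of the kernel, and $\tau^{2e}y=0$.
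\end{proof}

The exponents $e(t)$ are bounded on average.

\begin{lem}\label{lem:sum}
For $k,n\geq1$, we have $\sum_{l=1}^ne(k+l)\leq3n+\lambda(k)$.
\end{lem}

\begin{proof}
Let $\mu$ be the largest value of $\ord(k+l)$ for $1\leq l\leq n$, so that $\mu\leq\lambda(k)+n$. At most $n/2^i+1$ of the integers $k+l$ are divisible by $2^i$. Summing over $1\leq i\leq\mu$ gives $\sum\ord(k+l)\leq n+\mu$.
\end{proof}

\subsection{The gain on the torsion part}

The proof of the next proposition is a genericity argument in the style of Hopkins, Palmieri and Smith \cite{HPS}. It works with any positive number in place of $19$.

\begin{prop}\label{prop:torsion}
There is an integer $c\geq0$ such that $(\tau\theta)^c$ kills $\pi_{k,a}(T_{s,s'}\otimes U)$ whenever $s\leq s'$ and $a+19s\geq\frac k6+c$.
\end{prop}

\begin{proof}
Call $W$ \emph{good} if the statement holds for $U\otimes W$, with some constant. Bigraded shifts of good objects are good. So are extensions. Indeed, let $W'\to W\to W''$ be a cofiber sequence, where $W'$ and $W''$ have constants $c'$ and $c''$. Applying $(\tau\theta)^{c''}$ moves a class from $W$ into $W'$ and lowers $a+19s$ by $20c''$. So $c'+20c''$ is a constant for $W$.

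Let $Z$ be given by Theorem \ref{thm:smith} for $K=121$. The $B$-module $B\otimes\nu Z$ is free on generators of filtration $0$, so
\[\mathrm E_2^j(U\otimes\nu Z)_{k,a}=\Ext^{j,k+j}(N_{a-j}U\otimes_{\BP_*}\BP_*Z).\]
By Lemmas \ref{lem:smith} and \ref{lem:homology}(1), this vanishes if $k+j<6(a-j)-4+121j-c_Z$. That is, it vanishes if
\[a+19j>\frac{k+4+c_Z}6.\]
If this inequality holds for $j=s$, then it holds for all $j\geq s$. Lemma \ref{lem:segment}, with all the $a_j$ equal, now shows that $\nu Z$ is good.

Let $f\colon Q\to\one$ be the fiber of the unit map $\one\to\nu Z\otimes(\nu Z)^\vee$. Every Morava $K$-theory of $Z$ is nonzero, including rational and mod $2$ homology. Hence $\tau^{-1}f$ is zero in each of them. By the nilpotence theorem \cite[Theorem 3]{HS}, some tensor power of $\tau^{-1}f$ is null. Since $Q$ is compact, $\tau^rf^{\otimes n}=0$ for some $r$ and $n$. Thus $\tau^r\colon\one\to\Sigma^{0,r}\one$ factors through the cofiber $W$ of $f^{\otimes n}$.

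The object $W$ has a finite filtration with quotients $\nu Z\otimes(\nu Z)^\vee\otimes Q^{\otimes i}$. The cell filtration of $Z$ is exact on homology, so $\nu Z$, its dual and $Q$ are all finite extensions of bigraded spheres. Therefore $W$ is a finite extension of shifts of $\nu Z$, and is good. A class which dies after tensoring with $W$ is killed by $\tau^r$, so $\one$ is good as well.
\end{proof}

\subsection{Climbing the tower}

\begin{proof}[Proof of Theorem \ref{thm:line}]
Let $c$ be the constant of Proposition \ref{prop:torsion}, and put
\[w=c+2,\qquad a=\Bigl\lceil\frac k6+6\lambda(k)+37w+36\Bigr\rceil.\]
For all but finitely many $k$ we have $a\leq k/2$. The remaining $k$ are absorbed by enlarging $C_0$, since the Adams filtration on each positive stem is finite. So assume that $a\leq k/2$, and let $x\in\pi_k\Ss$ be $K(1)$-locally trivial, with Adams filtration at least $a$. We must show that $x=0$.

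Lift $x$ to $\pi_{k,a}\one$. The lift dies in $\pi_{k,a}\tau^{-1}L=\pi_kL_1\Ss$, so it comes from a class $x_0\in\pi_{k,a}G$. Put
\[D_i=\sum_{l=iw+1}^{(i+2)w-1}e(k+l),\qquad a_0=a,\qquad a_{i+1}=a_i-3D_i-c.\]
We will construct classes $x_i\in\pi_{k,a_i}(T_{iw}\otimes G)$ which map to $\tau^{a-a_i}x_0$. Here $a_i$ is allowed to be negative.

Suppose that $x_i$ has been constructed. Put $s=iw$, and let $y$ be the image of $x_i$ in $T_{s,s+2w}\otimes G$. We pass through the three pieces of $G$ given by \eqref{eq:G}.
\begin{enumerate}
\item By Proposition \ref{prop:local} and Lemma \ref{lem:segment}, $\tau^{D_i}\theta$ kills the image of $y$ in $T_{s,s+2w}\otimes\Sigma^{-1}X^0$. So $\tau^{D_i}\theta y$ lifts to a class $y'$ in $T_{s-1,s+2w-1}\otimes G'$.

\item In the same way, $\tau^{2D_i}\theta$ kills the image of $y'$ in $T_{s-1,s+2w-1}\otimes\Sigma^{-2}X^1$. So $\tau^{2D_i}\theta y'$ lifts to a class
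\[y''\in\pi_{k,a_i-3D_i}(T_{s-2,s+2w-2}\otimes U).\]

\item Each $l$ occurs in at most two of the sums $D_0,\dots,D_i$. By Lemma \ref{lem:sum},
\[a_i-3D_i\geq a-ic-6\bigl(3(i+2)w+\lambda(k)\bigr)\geq a-19s-36w-6\lambda(k).\]
It follows that
\[(a_i-3D_i)+19(s-2)\geq a-36w-6\lambda(k)-38\geq\frac k6+c.\]
Proposition \ref{prop:torsion} now gives $(\tau\theta)^cy''=0$.
\end{enumerate}
Altogether, $\tau^{3D_i+c}x_i$ dies in $T_{s-w,s+w}\otimes G$. Its image in $T_{s-w}\otimes G$ therefore lifts to $T_{s+w}\otimes G$, and we take this lift as $x_{i+1}$.

Finally, map $G$ to $\one$ and invert $\tau$. We find that $x$ lifts to $\pi_k\bigl((\Sigma^{-1}\BP/\Ss)^{\otimes iw}\bigr)$ for every $i$. The bottom cell of $\Sigma^{-1}\BP/\Ss$ is in degree $1$, so this group vanishes once $iw>k$. Hence $x=0$.
\end{proof}

\section{Further applications}\label{sec:app}

\subsection{Inertia groups}

The inertia group of a closed oriented $m$-manifold $M$ consists of the $\Sigma\in\Theta_m$ for which $M\#\Sigma$ is orientation-preservingly diffeomorphic to $M$. If $M$ is $(n-1)$-connected, then a mapping torus construction due to Wall shows that each such $\Sigma$ bounds an $(n-1)$-connected manifold \cite[Proposition 2.3]{Inertia}. Theorem \ref{thm:main} therefore improves the connectivity ratio in \cite[Theorem 1.4]{Inertia} from $5/12$ to $1/3$.

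\begin{cor}
Let $M$ be a closed, oriented, $(n-1)$-connected $m$-manifold with $5\leq m\leq3n-42\log_2n-C$. Then the inertia group of $M$ is contained in $\bP_{m+1}$. In particular, it is trivial if $m$ is even.
\end{cor}

\subsection{Adams filtration and the image of $J$}

As in \cite{Boundaries,BS}, let $\Gamma_2(k)$ be the least $s$ such that every element of $\pi_k\Ss_{(2)}$ of Adams filtration greater than $s$ lies in the subgroup generated by the image of $J$ and the $\mu$-family.

\begin{cor}
We have $\Gamma_2(k)\leq\frac k6+6\lambda(k)+O(1)$.
\end{cor}

\begin{proof}
Proposition \ref{prop:filtration}, with $n=k+1$, shows that the image of $J$ has filtration at least $\frac k2-O(\log k)$. The $\mu$-family has filtration at least $k/2$. So for large $k$, both lie above the bound of Theorem \ref{thm:line}. Given $x$ above that bound, Recollection \ref{rec:J} provides an element $x'$ of the subgroup they generate with the same $K(1)$-localization as $x$. Theorem \ref{thm:line} then gives $x=x'$.
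\end{proof}

\begin{thebibliography}{BHS23}

\bibitem[Abd26]{Abdallah} H.~H. Abdallah, \emph{On the cobordism groups of $O\langle n\rangle$-manifolds}, arXiv:2609.28804.

\bibitem[Ada66]{Adams} J.~F. Adams, \emph{On the groups $J(X)$. IV}, Topology 5 (1966).

\bibitem[BM13]{BM} M. Basterra and M. Mandell, \emph{The multiplication on BP}, J. Topol. 6 (2013).

\bibitem[Bou79]{Bousfield} A.~K. Bousfield, \emph{The localization of spectra with respect to homology}, Topology 18 (1979).

\bibitem[Bur22]{Big} R. Burklund, \emph{How big are the stable homotopy groups of spheres?}, with an appendix joint with A. Senger, arXiv:2203.00670.

\bibitem[BHS20]{Inertia} R. Burklund, J. Hahn and A. Senger, \emph{Inertia groups in the metastable range}, Amer. J. Math.; numbering as in arXiv:2010.09869.

\bibitem[BHS23]{Boundaries} R. Burklund, J. Hahn and A. Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, Acta Math. 231 (2023).

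\bibitem[BS20]{BS} R. Burklund and A. Senger, \emph{On the high-dimensional geography problem}, arXiv preprint, July 2020.

\bibitem[DM81]{DM81} D.~M. Davis and M. Mahowald, \emph{$v_1$- and $v_2$-periodicity in stable homotopy theory}, Amer. J. Math. 103 (1981).

\bibitem[DM89]{DM89} D.~M. Davis and M. Mahowald, \emph{The image of the stable $J$-homomorphism}, Topology 28 (1989).

\bibitem[Gon00]{Gonzalez} J. Gonz\'alez, \emph{A vanishing line in the $BP\langle1\rangle$-Adams spectral sequence}, Topology 39 (2000).

\bibitem[HPS99]{HPS} M.~J. Hopkins, J.~H. Palmieri and J.~H. Smith, \emph{Vanishing lines in generalized Adams spectral sequences are generic}, Geom. Topol. 3 (1999).

\bibitem[HS98]{HS} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory. II}, Ann. of Math. 148 (1998).

\bibitem[HPS97]{HPStr} M. Hovey, J.~H. Palmieri and N.~P. Strickland, \emph{Axiomatic stable homotopy theory}, Mem. Amer. Math. Soc. 128 (1997).

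\bibitem[KM63]{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres. I}, Ann. of Math. 77 (1963).

\bibitem[LWX24]{LWX} W. Lin, G. Wang and Z. Xu, \emph{On the last Kervaire invariant problem}, arXiv:2412.10879.

\bibitem[Mah77]{Mah77} M. Mahowald, \emph{A new infinite family in ${}_2\pi_*^s$}, Topology 16 (1977).

\bibitem[Mah81]{Mah81} M. Mahowald, \emph{$bo$-resolutions}, Pacific J. Math. 92 (1981).

\bibitem[Mat17]{Mathew} A. Mathew, \emph{Examples of descent up to nilpotence}, arXiv:1701.01528.

\bibitem[Mil81]{Miller} H.~R. Miller, \emph{On relations between Adams spectral sequences, with an application to the stable homotopy of a Moore space}, J. Pure Appl. Algebra 20 (1981).

\bibitem[Pst23]{Pst} P. Pstr\k{a}gowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. 232 (2023).

\bibitem[Qui71]{Quillen} D. Quillen, \emph{The Adams conjecture}, Topology 10 (1971).

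\bibitem[Rav86]{Green} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem[Rav92]{Orange} D.~C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies 128, 1992.

\bibitem[SZ22]{SZ} A. Senger and A.~Y. Zhang, \emph{Inertia groups of $(n-1)$-connected $2n$-manifolds}, arXiv:2211.00782.

\bibitem[Sto85]{Stolz} S. Stolz, \emph{Hochzusammenh\"angende Mannigfaltigkeiten und ihre R\"ander}, Lecture Notes in Math. 1116, Springer, 1985.

\bibitem[Sto63]{Stong} R.~E. Stong, \emph{Determination of $H^*(BO(k,\dots,\infty),Z_2)$ and $H^*(BU(k,\dots,\infty),Z_2)$}, Trans. Amer. Math. Soc. 107 (1963).

\bibitem[Wal62]{Wall} C.~T.~C. Wall, \emph{Classification of $(n-1)$-connected $2n$-manifolds}, Ann. of Math. 75 (1962).

\end{thebibliography}

\end{document}
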